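\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{convention}[theorem]{Convention}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\sH{\mathcal{H}}
\def\sL{\mathcal{L}}
\def\sM{\mathcal{M}}
\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\title[Immersive limits and small eigenvalues]{Immersive limits and small eigenvalues on strata of translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yoccoz conjectured that Selberg's eigenvalue conjecture extends to strata of translation surfaces: no complementary series should occur in $L^2$ of a congruence cover of a component of a stratum. We show that this is false in every genus $g \geq 2$. For the hyperelliptic components with $g \geq 33$ no cover is needed, and the first eigenvalue is at most $16/(2g-1)$. So the Masur--Veech measures have no spectral gap which is uniform in the genus. The eigenvalues come from modular forms of small weight, whose growth we control by taking limits in Hooper's space of all translation structures.
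\end{abstract}
\maketitle

\section{Introduction}
A {\em closed translation surface} is a compact Riemann surface with a non-zero holomorphic $1$-form. A {\em stratum} is the moduli space of such surfaces with zeros of prescribed orders. The group $\SL(2,\R)$ acts on the unit area surfaces in each component of a stratum, preserving the finite {\em Masur--Veech measure} \cite{Mas82}, \cite{Vee82}. The action determines a Laplacian along the orbits, and we write $\lambda_1$ for the bottom of its non-trivial spectrum.

In genus one, the congruence covers of the stratum lie over the modular curves, and Selberg conjectured that they all satisfy $\lambda_1 \geq \frac14$. Yoccoz conjectured the same for all congruence covers of all components of strata. The question is raised in \cite{AG13}, and the conjecture is stated in \cite{Mag19}. The purpose of this article is to disprove Yoccoz's conjecture.

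For context, we list what was known.
\begin{itemize}
\item In genus one, Selberg proved $\lambda_1 \geq \frac{3}{16}$ \cite{Sel65}, and Kim and Sarnak proved $\lambda_1 \geq \frac{975}{4096}$ \cite{Kim03}.
\item Every component has $\lambda_1>0$, by Avila, Gou\"ezel and Yoccoz \cite{AGY06}. Avila and Gou\"ezel showed that its spectrum in $[0,\frac14)$ consists of isolated eigenvalues of finite multiplicity \cite{AG13}. They left open whether there are any besides $0$.
\item For each component, Magee proved a positive lower bound for $\lambda_1$ which is uniform over the congruence covers of level coprime to a fixed integer \cite{Mag19}.
\item Some Teichm\"uller curves have $\lambda_1<\frac14$; see \cite{AG13} and \cite{MW13}. These curves have Masur--Veech measure zero, so they do not bear on the conjecture.
\end{itemize}
We know of no component of genus at least two for which the conjecture had been decided.

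Our argument has three sources. The first is the classical description of certain strata as families of plane curves which deform a simple singularity \cite{Pin74}, \cite{LM14}. The parameters of these families behave like modular forms of small weight. The second is Hooper's immersive topology \cite{Hoo13}, in which closed surfaces can converge to incomplete surfaces of infinite area. The singular curves in our families are such limits, and this lets us prove the growth condition for the forms. The third is the method of Hersch \cite{Her70}, Yang and Yau \cite{YY80}, and Bourguignon, Li and Yau \cite{BLY94}, which bounds $\lambda_1$ using a holomorphic map of small degree to projective space. Zograf \cite{Zog87} and Abramovich \cite{Abr96} applied this method to modular curves, to bound genus and gonality from below. We adapt it to an invariant measure whose orbits are not closed.

The paper is arranged as follows. In \S \ref{sect:strata}, we define the covers and their Laplacians. In \S \ref{sect:immersions}, we recall the immersive topology. Our results are stated in \S \ref{sect:results}, and \S \ref{sect:approach} states the two theorems from which they follow. A guide to the proofs is given in \S \ref{sect:outline}.

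\section{Strata and their covers}
\label{sect:strata}
\subsection{Definition of the congruence covers}
Let $\sH$ be a connected component of a stratum in genus $g \geq 2$, with surfaces of all areas allowed. Components are named as in the classification of Kontsevich and Zorich \cite{KZ03}. For $q \geq 1$, a {\em level $q$ structure} on $(X,\omega) \in \sH$ is a basis of $H_1(X;\Z/q)$. The surfaces with level $q$ structure form a finite orbifold cover of $\sH$, whose components are permuted transitively by changes of basis. We write $\sH[q]$ for any one of them, so that $\sH[1]=\sH$. The relative periods of $\omega$ give holomorphic orbifold charts on $\sH[q]$, called {\em period charts}.

An orientation preserving $\R$-linear map of $\C$ acts on $\sH[q]$ by postcomposition with the translation charts. In particular, $c \in \C^*$ acts by multiplying $\omega$ by $c$. Let $\mu$ be the lift of the Masur--Veech measure to the unit area locus of $\sH[q]$, normalized to be a probability measure. It is invariant and ergodic under $\SL(2,\R)$. (The Hopf argument of \cite{Mas82} and \cite{Vee86} applies on any connected finite cover.)

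We write $\sys(S)$ for the length of the shortest saddle connection of $S$. Observe that
\begin{equation}
\label{eq:distortion}
|\log \sys(\gamma S)-\log \sys(S)| \leq \log \|\gamma\| \quad \text{for $\gamma \in \SL(2,\R)$.}
\end{equation}

\begin{convention}
For $n \geq 5$, we use $\sH_n$ to denote the component $\sH^{hyp}(2g-2)$ if $n=2g+1$, and the component $\sH^{hyp}(g-1,g-1)$ if $n=2g+2$. Thus $\sH_5=\sH(2)$.
\end{convention}

\subsection{The Laplacian}
\label{sect:laplacian}
The Casimir operator restricts to a self-adjoint operator $\sL \geq 0$ on the $\SO(2)$-invariant functions in $L^2(\mu)$. We normalize it to be the Laplacian of curvature $-1$ along the Teichm\"uller disks. By ergodicity, its kernel consists of the constants. We define $\lambda_1(\sH[q])$ to be the bottom of its spectrum on their orthogonal complement. The complementary series correspond to the spectrum in $(0,\frac14)$. So Yoccoz's conjecture says that $\lambda_1(\sH[q]) \geq \frac14$ for all $\sH$ and $q$.

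For $0<\Lambda \leq \frac14$, let $J(\Lambda)$ be the rank of the spectral projection of $\sL$ onto $[0,\Lambda)$. Thus $J(\Lambda)>1$ if and only if $\lambda_1<\Lambda$.

We will work with $\sL$ through circle averages. For $z \in \C$ with $|z|<1$, let $S_z$ be the image of $S$ under $w \mapsto w+z\bar w$. The periods of $S_z$ are affine functions of $z$, so $z \mapsto S_z$ is holomorphic. The formula $\gamma_zS=(1-|z|^2)^{-1/2}S_z$ defines an element $\gamma_z \in \SL(2,\R)$. For $0<\rho<1$, set
$$A_\rho f(S)=\avg_{|z|=\rho} f(\gamma_z S).$$
On $\SO(2)$-invariant functions we have $A_\rho=\varphi_{\sL}(\rho)$, where $\varphi_\lambda$ is the spherical function
\begin{equation}
\label{eq:spherical}
\varphi_\lambda(\rho)=\avg_{|z|=\rho} \Big(\frac{1-\rho^2}{|1-z|^2}\Big)^{s}, \qquad \lambda=s(1-s).
\end{equation}
We use two standard properties. First, $\varphi_\lambda(\rho)=1-\lambda \rho^2+O(\rho^4)$ as $\rho \to 0$. Second, if $0 \leq \Lambda \leq \frac14$ and $\lambda \geq \Lambda$, then $\varphi_\lambda(\rho) \leq \varphi_\Lambda(\rho) \leq 1$.

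\section{Immersions and limits}
\label{sect:immersions}
We recall some definitions from \cite{Hoo13}. Let $\sM$ be the set of isomorphism classes of connected surfaces equipped with a translation atlas and a basepoint. These surfaces have no singular points, and they may be incomplete or have infinite area. A closed translation surface gives an element of $\sM$ once we delete the zeros and choose a basepoint.

An {\em open} or {\em closed disk} is a subset of such a surface which is homeomorphic to an open or closed disk and has the basepoint in its interior. An {\em immersion} of a disk into $S \in \sM$ is a continuous map which preserves basepoints and is a translation in local charts. It is unique if it exists. The {\em immersive topology} on $\sM$ is generated by the sets of surfaces $S$ satisfying one of the following conditions:
\begin{enumerate}
\item[(I1)] A given closed disk $D$ immerses in $S$.
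\item[(I2)] $D$ immerses in $S$, and the image of a given open subset of the interior of $D$ contains the basepoint.
\item[(I3)] $D$ immerses in $S$, and the image of a given closed subset of $D$ misses the basepoint.
\item[(I4)] A given open disk $U$ does not immerse in $S$.
\end{enumerate}

\begin{theorem}[Hooper \cite{Hoo13}]
\label{thm:hooper}
The immersive topology on $\sM$ is Hausdorff.
\end{theorem}

\section{Main Results}
\label{sect:results}
Our first result gives a counterexample in each genus.

\begin{theorem}[Congruence covers]
\label{thm:covers}
Yoccoz's conjecture fails in every genus $g \geq 2$. In genus two, three and four we have
$$\lambda_1\big(\sH(2)[3]\big) \leq \frac{4}{27}, \qquad
\lambda_1\big(\sH^{odd}(4)[2]\big) \leq \frac{6}{25},$$
$$\lambda_1\big(\sH(3,1)[2]\big) \leq \frac{7}{48}, \qquad
\lambda_1\big(\sH^{even}(6)[2]\big) \leq \frac{4}{49}.$$
In genus $g \geq 5$, that is for $n \geq 11$, we have
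$$\lambda_1\big(\sH_n[2]\big) \leq \frac{2(n-1)}{(n-2)^2}<\frac14.$$
\end{theorem}

Since $\frac{4}{27}<\frac{3}{16}$, the bound in Selberg's theorem also fails in genus two.

In large genus, small eigenvalues appear on the components themselves.

\begin{theorem}[No uniform gap]
\label{thm:gap}
If $g \geq 33$, that is if $n \geq 67$, then for every $q \geq 1$ we have
$$\lambda_1\big(\sH_n[q]\big) \leq \lambda_1(\sH_n) \leq \frac{16}{n-2}<\frac14.$$
\end{theorem}

\begin{theorem}[Many small eigenvalues]
\label{thm:many}
For each $\Lambda \in (0,\frac14]$ there is a $c>0$ so that, for all large $n$, the Laplacian of $\sH_n$ has at least $e^{c \sqrt n}$ eigenvalues in $(0,\Lambda)$, counted with multiplicity.
\end{theorem}

These results limit the rate of mixing of the Teichm\"uller flow $a_\tau=\mathrm{diag}(e^\tau,e^{-\tau})$.

\begin{corollary}[Slow mixing]
\label{cor:mixing}
For $n \geq 67$, there is a real $\SO(2)$-invariant function $f$ on the unit area locus of $\sH_n$, with mean zero and $L^2$ norm one, so that
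$$\int f(a_\tau S) f(S)\,d\mu(S) \geq e^{-64\tau/(n-2)} \quad \text{for all $\tau \geq 0$.}$$
\end{corollary}

We make no claim about the remaining components. In particular, we do not decide whether $\lambda_1 \geq \frac14$ for the principal strata.

\section{General Approach}
\label{sect:approach}
We first explain the idea for $\sH_n$. A surface in $\sH_n$ can be written as $y^2=\prod_{i=1}^n (x-a_i)$ with $\sum a_i=0$ and $\omega=dx/2y$. Multiplying the $a_i$ by $c$ multiplies $\omega$ by $c^{-(n-2)/2}$. So the $a_i$ are holomorphic functions of the periods, homogeneous of the small degree $-2/(n-2)$. We will see that this forces the shape of the configuration $(a_1,\ldots,a_n)$ to change slowly, on average, along orbits. The shape is therefore an almost invariant function.

To make this precise, we define a {\em form of weight $k>0$ and rank $N$} on $\sH[q]$. It is a collection of holomorphic maps $\sigma$ to column vectors in $\C^N$, defined on period charts which cover $\sH[q]$, with the following properties:
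\begin{enumerate}
\item[(F1)] The Hermitian matrices $\sigma\sigma^*$ define a single-valued function $H$ on $\sH[q]$.
\item[(F2)] $H(cS)=|c|^{-2k}H(S)$ for all $c \in \C^*$.
\item[(F3)] The function $\sys^{2k} \cdot \tr H$ is bounded.
\item[(F4)] For each non-zero $\xi \in \C^N$, we have $H\xi \neq 0$ at $\mu$-almost every point.
\end{enumerate}

\begin{theorem}[Counting Theorem]
\label{thm:counting}
If $\sH[q]$ carries a form of weight $k$ and rank $N$, then
$$J(\Lambda) \geq N\Big(1-\frac{k}{\Lambda}\Big) \quad \text{for all $\Lambda \in (0,\tfrac14]$.}$$
In particular, if $N \geq 2$ and $\frac{kN}{N-1}<\frac14$, then $\lambda_1(\sH[q]) \leq \frac{kN}{N-1}$.
\end{theorem}

\begin{theorem}[Existence Theorem]
\label{thm:existence}
There are forms with the following weights and ranks.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
\text{space} & \sH(2)[3] & \sH^{odd}(4)[2] & \sH(3,1)[2] & \sH^{even}(6)[2] & \sH_n[2] \\ \hline
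k & 1/9 & 1/5 & 1/8 & 1/14 & 2/(n-2) \\
N & 4 & 6 & 7 & 8 & n-1
\end{array}$$
Moreover, for $2 \leq d \leq n$, the space $\sH_n$ carries a form of weight $2d/(n-2)$ whose rank is the number of partitions of $d$ with no part equal to $1$.
\end{theorem}

Condition (F3) plays the role of holomorphy at the cusps. It compares an algebraic quantity with the flat geometry of a degenerating surface, and we prove it using the immersive topology.

\section{Outline of remainder of paper}
\label{sect:outline}
In \S \ref{sect:curves}, we collect the classical facts we need about plane curves and reflection groups.

In \S \ref{sect:limits}, we show that these curves vary continuously in $\sM$, even where they become singular. We deduce an upper bound for the shortest saddle connection.

In \S \ref{sect:forms}, we construct the forms and prove Theorem \ref{thm:existence}.

In \S \ref{sect:counting}, we prove Theorem \ref{thm:counting}. This section is independent of the previous three.

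In \S \ref{sect:eigenvalues}, we deduce the results of \S \ref{sect:results}.

\section{Plane curves}
\label{sect:curves}
Nothing in this section is new.

\subsection{Normal forms}
Each row of the following table gives a component $\sH$, a polynomial $F_0$, a list of monomials $M_1,\ldots,M_r$, and weights $w_x,w_y$ for which $F_0$ is homogeneous of degree $h$. We set $\nu=h-w_x-w_y$.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|c|c}
\text{type} & \sH & F_0 & M_1,\ldots,M_r & w_x,w_y & h & \nu\\ \hline
A_{n-1} & \sH_n & y^2-x^n & 1,x,\ldots,x^{n-2} & 1,\frac n2 & n & \frac{n-2}{2}\\
E_6 & \sH^{odd}(4) & y^3+x^4 & x^iy^j \ (i \leq 2,\ j \leq 1) & 3,4 & 12 & 5\\
E_7 & \sH(3,1) & x^3+xy^3 & 1,y,x,y^2,xy,x^2,x^2y & 6,4 & 18 & 8\\
E_8 & \sH^{even}(6) & y^3+x^5 & x^iy^j \ (i \leq 3,\ j \leq 1) & 6,10 & 30 & 14
\end{array}$$
Let $m_1,\ldots,m_e$ be the orders of the zeros of surfaces in $\sH$, so $e$ is $1$ or $2$. In each row,
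\begin{equation}
\label{eq:r}
r=1+\sum_{i=1}^e (m_i+1)=\dim_\C \sH.
\end{equation}
For $t$ in $T=\C^r$, define
$$F_t=F_0+\sum_{i=1}^r t_iM_i, \qquad C_t=\{F_t=0\} \subset \C^2, \qquad \omega_t=\frac{dx}{\partial_y F_t}=-\frac{dy}{\partial_x F_t}.$$
The curve $C_t$ has finitely many singular points, and $\omega_t$ is holomorphic and non-zero away from them. Let $T^\circ$ be the set of $t$ for which $C_t$ is smooth.

Let $d_i$ be $h$ minus the weighted degree of $M_i$. This is a positive integer. We write $c \cdot t=(c^{d_i}t_i)$ and $\|t\|=\max_i |t_i|^{1/d_i}$. For $u \in \C$, the map $\Psi_u(x,y)=(e^{w_xu}x,e^{w_yu}y)$ satisfies
\begin{equation}
\label{eq:scaling}
\Psi_u(C_t)=C_{e^u \cdot t} \quad \text{and} \quad \Psi_u^*\,\omega_{e^u \cdot t}=e^{-\nu u}\omega_t.
\end{equation}

\begin{proposition}
\label{prop:normal}
In each row of the table, the following statements hold.
\begin{enumerate}
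\item Adding $e$ points at infinity to each $C_t$ gives a proper family of curves $X_t$ over $T$, smooth along the added points. Near the $i$-th point, $\omega_t$ is holomorphic, depends holomorphically on $t$, and has a zero of order $m_i$. If $t \in T^\circ$, then $(X_t,\omega_t) \in \sH$.
\item Every point of $\sH$ has a period chart over which the family of surfaces is the pullback of $(X_t,\omega_t)$ by a holomorphic map to $T^\circ$.
\item Let $t,t' \in T^\circ$. Suppose an isomorphism $X_t \to X_{t'}$ pulls $\omega_{t'}$ back to a multiple of $\omega_t$. Then $t'=e^u \cdot t$ for some $u$, and the isomorphism is $\Psi_u$, possibly composed in type $A$ with the hyperelliptic involution.
\end{enumerate}
\end{proposition}

See \cite{Pin74} and \cite{LM14}. We recall the derivation. In type $A$, take $x$ to be the hyperelliptic map, with the zeros of $\omega$ over $\infty$. In types $E_6$ and $E_8$, the Weierstrass semigroup of the zero is $\langle 3,4\rangle$ or $\langle 3,5 \rangle$, and we take $x$ and $y$ to have these pole orders. In type $E_7$, the canonical model is a smooth quartic. We send the line cut out by $\omega$ to infinity, with the two zeros on the coordinate axes.

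These choices can be made holomorphically in families, because the linear systems involved have constant dimension. Apart from scalings, we may still translate $x$ and $y$, and in types $E_6$ and $E_8$ we may add a multiple of $x$ to $y$. There is exactly one way to use this freedom to remove the monomials which are missing from the table. A scaling then makes $\omega=\omega_t$. For (1), use the closure in the projective plane in type $E_7$, and use $x^{-1}$, $x^{-1/2}$ or $x^{-1/3}$ as the coordinate at infinity in the other types.

\subsection{Reflection groups}
The polynomials $F_t$ are the miniversal deformations of the simple singularities of the listed types. In each row, let $W$ be the Weyl group of that type, acting unitarily on $V=\C^r$, and put $q=2$ and $\kappa=1$. In type $A_4$ we allow a second choice: $W$ is the unitary reflection group $G_{32}$ acting on $V=\C^4$, with $q=3$ and $\kappa=6$. (The degrees of $G_{32}$ are $12,18,24,30$, and those of $A_4$ are $2,3,4,5$.) In all cases, the pointwise stabilizer of each mirror has order $q$. Let $V^\circ$ be the complement of the mirrors.

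\begin{proposition}
\label{prop:reflection}
For each of these choices, the following statements hold.
\begin{enumerate}
\item There is a polynomial map $\theta:V \to T$ which identifies $T$ with $V/W$, so that $\theta(ca)=c^\kappa \cdot \theta(a)$ and $\theta^{-1}(T^\circ)=V^\circ$.
\item The monodromy of the family $X_t$ around a generic point of $T \smallsetminus T^\circ$ is a Dehn twist. The monodromy group contains the twists in two curves with intersection number one.
\item If $t \neq 0$, the sum of the Milnor numbers of the singular points of $C_t$ is less than $r$.
\item A normal subgroup of $W$ either consists of scalars or has abelian quotient.
\end{enumerate}
\end{proposition}

For the Weyl groups, statements (1)--(3) belong to the theory of Arnold and Brieskorn; see \cite{Bri71}, \cite{Loo74} and \cite[Chapters 2 and 3]{AGV88}. For $G_{32}$, statement (1) is the theorem of Orlik and Solomon that a Shephard group has the same discriminant as its associated Coxeter group \cite{OS88}. Statement (4) holds because the center of $W$ consists of scalars, and the quotient of $W$ by its center either is simple or has just one proper non-trivial normal subgroup, of index two; see \cite{LT09}.

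\section{Limits of infinite area}
\label{sect:limits}
Fix a row of the table. For $t \in T$ and a smooth point $P$ of $C_t$, let $S(t,P) \in \sM$ be the component of the smooth locus of $C_t$ containing $P$. It has basepoint $P$ and the translation structure given by $\omega_t$.

\subsection{Continuity}
\begin{proposition}
\label{prop:continuity}
Suppose $t_j \to t$, and suppose that smooth points $P_j \in C_{t_j}$ converge to a smooth point $P \in C_t$. Then $S(t_j,P_j) \to S(t,P)$ in $\sM$.
\end{proposition}
\begin{proof}
Write $S_j=S(t_j,P_j)$ and $S=S(t,P)$. The polynomial vector field $Y_t=(\partial_yF_t,-\partial_xF_t)$ is tangent to $C_t$ and satisfies $\omega_t(Y_t)=1$. It vanishes at the singular points, so its non-constant trajectories never reach them. An immersion of a disk into $S$ is therefore the same thing as a $\C^2$-valued solution of
$$\frac{d\iota}{dw}=Y_t(\iota)$$
which takes the value $P$ at the basepoint. Here $w$ is a local translation coordinate.

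Suppose $\iota$ is an immersion of a closed disk $D$ into $S$. It lifts to the universal cover of $S$, where its image lies in a compact disk with smooth boundary. Solutions of an ordinary differential equation on such a disk depend continuously on the equation and on the initial value. So for large $j$ there are immersions $\iota_j$ of $D$ into $S_j$, and $\iota_j \to \iota$ uniformly as maps to $\C^2$. Thus conditions (I1) and (I3) pass from $S$ to $S_j$ for large $j$.

For (I2), suppose $\iota(p)=P$ for a point $p$ of the given open subset. The points $\iota_j(p)$ and $P_j$ lie on $C_{t_j}$ and both tend to the smooth point $P$. So the complex flow of $Y_{t_j}$ carries the first to the second in a time $w_j \to 0$. Then $P_j=\iota_j(p+w_j)$, and $p+w_j$ lies in the open subset for large $j$.

For (I4), suppose an open disk $U$ has immersions $\iota_j$ into infinitely many $S_j$. We must show that it immerses in $S$. Let $K \subset U$ be compact, and choose $\epsilon>0$ so that each point of $K$ is the center of a Euclidean ball of radius $\epsilon$ in $U$. Then each point of $\iota_j(K)$ is at flat distance at least $\epsilon$ from the points at infinity. By Proposition \ref{prop:normal}(1), there is an $R$, independent of $j$, so that every point of $C_{t_j}$ of norm greater than $R$ is closer than $\epsilon$ to a point at infinity. So the $\iota_j$ are uniformly bounded on $K$. By Montel's theorem, a subsequence converges locally uniformly on $U$. The limit solves the equation for $Y_t$, so it is an immersion into $S$.
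\end{proof}

\subsection{The systole bound}
\begin{theorem}[Systole Theorem]
\label{thm:systole}
There is a constant $C$ so that
$$\|t\|^{\nu} \sys(X_t,\omega_t) \leq C \quad \text{for all $t \in T^\circ$.}$$
\end{theorem}
\begin{proof}
By equation \ref{eq:scaling}, the left side is unchanged when $t$ is replaced by $c \cdot t$. So if the theorem fails, there are $t_j \in T^\circ$ with $\|t_j\|=1$ whose systoles tend to infinity. We may assume that $t_j \to t$, and then $t \neq 0$. We will identify the components of $C_t$ by computing a limit in $\sM$ in two ways.

Fix $i \leq e$ and write $m=m_i$. By Proposition \ref{prop:normal}(1), for parameters near $t$ there is a coordinate $\zeta$ at the $i$-th point at infinity, holomorphic in the parameter, in which the $1$-form is $d(\zeta^{m+1})$. Fix a small $\zeta_0 \neq 0$, and let $P_j \in C_{t_j}$ and $P \in C_t$ be the points with $\zeta=\zeta_0$. Let $\Gamma \in \sM$ be the infinite cone $\big(\C^*,d(\zeta^{m+1})\big)$ with basepoint $\zeta_0$.

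We claim that $S_j=S(t_j,P_j)$ converges to $\Gamma$. In a closed translation surface, the open ball of radius $\frac12\sys$ about a zero is an embedded cone. So for each $R$ and all large $j$, the balls of radius $R$ about the basepoints of $S_j$ and $\Gamma$ are isomorphic. A closed disk immersed in $\Gamma$ lies in one of these balls, so conditions (I1)--(I3) pass from $\Gamma$ to $S_j$. Now suppose an open disk $U$ immerses in infinitely many $S_j$. Immersions preserve lengths of paths, so the ball of radius $R$ about the basepoint of $U$ maps to $\Gamma$ by a local translation, for every $R$. These maps agree by uniqueness, and together they immerse $U$ in $\Gamma$. This deals with (I4) and proves the claim.

By Proposition \ref{prop:continuity} and Theorem \ref{thm:hooper}, the surface $S(t,P)$ is isomorphic to $\Gamma$. So it has exactly two punctures. One is the $i$-th point at infinity. At the other, $\omega_t$ has a pole of order $m_i+2$, so this puncture is a branch of $C_t$ at a singular point. Different values of $i$ give different components, and hence different branches.

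At a singular point of a plane curve, $\omega_t$ has a pole of some order $n_b \geq 1$ on each branch $b$, and $\sum_b n_b$ is twice the delta invariant \cite[Chapter IV]{Ser59}. By Milnor's formula \cite[\S 10]{Mil68}, the Milnor number of the point is therefore $1+\sum_b (n_b-1)$. Summing over the singular points, we see that the total Milnor number of $C_t$ is at least $1+\sum_i (m_i+1)$. This equals $r$ by equation \ref{eq:r}. Since $t \neq 0$, we have contradicted Proposition \ref{prop:reflection}(3).
\end{proof}

\section{Forms of small weight}
\label{sect:forms}
\subsection{Level structures}
Fix one of the choices of $W$, $q$ and $\kappa$ from \S \ref{sect:curves}. The map $\theta:V^\circ \to T^\circ$ is a Galois cover with group $W$. The fundamental group of $V^\circ$ is generated by meridians of the mirrors. By Proposition \ref{prop:reflection}(2), these act by $q$-th powers of Dehn twists, which are trivial on homology modulo $q$. So the monodromy modulo $q$ over $T^\circ$ factors through a homomorphism
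$$\chi:W \to \Sp(2g,\Z/q),$$
and the surfaces $X_{\theta(a)}$ carry a level $q$ structure depending continuously on $a \in V^\circ$. Choosing one, we get a holomorphic map $\Phi:V^\circ \to \sH[q]$. The maps $\Psi_{\kappa u}$ preserve this structure, by continuity in $u$. So equation \ref{eq:scaling} gives
\begin{equation}
\label{eq:Phi}
\Phi(e^ua)=e^{-\kappa\nu u}\,\Phi(a).
\end{equation}

\begin{lemma}
\label{lem:level}
If $\Phi(a')=\Phi(a)$, then $a'=ca$ with $|c|=1$. The map $\Phi$ is surjective, and has a holomorphic right inverse on a period chart about each point of $\sH[q]$.
\end{lemma}
\begin{proof}
The image of $\chi$ contains the transvections in two vectors with intersection number one. These do not commute, even modulo $\pm 1$. By Proposition \ref{prop:reflection}(4), the normal subgroup $\chi^{-1}(\pm 1)$ consists of scalars.

Suppose $\Phi(a')=\Phi(a)$. By Proposition \ref{prop:normal}(3), there is a $u$ so that $\theta(a')=\theta(e^ua)$ and so that the level structures at $a'$ and $e^ua$ agree up to sign. So $a'=we^ua$ for some $w \in \chi^{-1}(\pm1)$, and $a'$ is a scalar multiple of $a$. Comparing areas in equation \ref{eq:Phi} shows that the scalar has modulus one.

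Now let $S=\Phi(a)$. Proposition \ref{prop:normal}(2) gives a holomorphic map $t(\cdot)$ on a chart about $S$. After composing with one of the maps in Proposition \ref{prop:normal}(3), we may assume that $t(S)=\theta(a)$ and that the two identifications of $S$ with $X_{\theta(a)}$ agree. Lift $t(\cdot)$ through $\theta$ to a map sending $S$ to $a$. The level structures agree at $S$, and hence nearby. So the lift is a right inverse of $\Phi$. In particular, the image of $\Phi$ is open.

The image is also closed. Suppose $\Phi(a_j) \to S$, and choose $t(\cdot)$ on a chart about $S$. Then $\theta(a_j)=c_j \cdot t(\Phi(a_j))$ with $|c_j|=1$. So the $a_j$ stay in a compact subset of $V^\circ$, and $S$ is the image of any accumulation point. Since $\sH[q]$ is connected, $\Phi$ is surjective.
\end{proof}

\subsection{Proof of the Existence Theorem}
\begin{proof}[Proof of Theorem \ref{thm:existence}]
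For the first statement, we take the maps $\sigma$ to be the local right inverses of $\Phi$. We claim that they define a form of weight $k=1/(\kappa\nu)$ and rank $r$. These are the values in the table.

Property (F1) is given by Lemma \ref{lem:level}, and (F2) by equation \ref{eq:Phi}. The map $\theta$ is homogeneous and vanishes only at the origin, so $|a|^\kappa \leq C\|\theta(a)\|$ for some constant $C$. Then $|a|^{\kappa\nu}\sys \Phi(a)$ is bounded by Theorem \ref{thm:systole}, which is (F3). Each $\sigma$ is a holomorphic map with finite fibers between manifolds of dimension $r$, so it is open. Therefore the set where $H\xi=0$ is a proper analytic subset of each chart. It is also invariant under scaling, so it has $\mu$-measure zero. This is (F4).

For the second statement we work in type $A_{n-1}$, where the $d_i$ are $2,\ldots,n$. On a chart as in Proposition \ref{prop:normal}(2), let $\sigma$ be the vector of all monomials of weighted degree $d$ in the coordinates of $t$. These monomials correspond to the partitions of $d$ with no part equal to $1$. Two parameters which give the same surface are related by $t'=c \cdot t$ with $|c|=1$, which gives (F1). Equation \ref{eq:scaling} gives (F2) with $k=d/\nu$. Each monomial has modulus at most $\|t\|^d$, so Theorem \ref{thm:systole} gives (F3). The map $t(\cdot)$ is open and the monomials are linearly independent, so (F4) follows as before.
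\end{proof}

\section{The counting theorem}
\label{sect:counting}
Fix a form of weight $k$ and rank $N$ on $\sH[q]$. Let $Q=H/\tr H$ be the orthogonal projection onto the line spanned by $\sigma$. It is defined almost everywhere by (F4), and is invariant under $\C^*$ by (F2).

\subsection{Balancing}
The following normalization is the one used in \cite{BLY94}.

\begin{lemma}
\label{lem:balance}
There is a $B \in \SL(N,\C)$ so that, after replacing each $\sigma$ by $B\sigma$, we have $\int Q\,d\mu=I/N$.
\end{lemma}
\begin{proof}
Such a replacement preserves (F1)--(F4). Define $E(B)=\int \log \tr(BQB^*)\,d\mu$. The integrand lies between $-2(N-1)\log\|B\|$ and $2\log\|B\|$, so $E$ is continuous.

Suppose $\|B_j\| \to \infty$ and $B_j/\|B_j\| \to B_\infty$. By (F4), we have $\tr(B_\infty QB_\infty^*)>0$ almost everywhere. Bounded convergence then gives $E(B_j)/\log\|B_j\| \to 2$. It follows that $E$ attains its minimum, and after a replacement we may assume it does so at $I$. Differentiating there gives $\int \tr(ZQ)\,d\mu=0$ for all traceless Hermitian $Z$. So $\int Q\,d\mu$ is scalar, and its trace is one.
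\end{proof}

\subsection{Growth along orbits}
Fix $\rho \in (0,1)$ and write $A=A_\rho$. For a unit area surface $S$ with $H(S) \neq 0$, define
$$G(S)=\avg_{|z|=\rho} \log \tr H(S_z)-\log \tr H(S).$$
Locally $\tr H(S_z)=|\sigma(S_z)|^2$, so its logarithm is subharmonic in $z$. Hence $G \geq 0$.

The next lemma takes the place of the degree of a map from a compact curve. Averaging over Teichm\"uller disks to compute a degree is familiar from \cite{EKZ14}. We need only an inequality, and (F3) is enough for this.

\begin{lemma}
\label{lem:growth}
We have $\int G\,d\mu \leq -k\log(1-\rho^2)$.
\end{lemma}
\begin{proof}
Let $\ell=\log \sys$ and $v=\log \tr H+2k\ell$. By (F2), we have $H(\gamma_zS)=(1-|z|^2)^kH(S_z)$. Therefore
\begin{equation}
\label{eq:Av}
Av-v=G+k\log(1-\rho^2)+2k(A\ell-\ell).
\end{equation}
Since $\mu$ is invariant, $\int (Af-f)\,d\mu=0$ for every bounded measurable $f$.

First apply this to the truncation of $\ell$ to $[-R,R]$. By equation \ref{eq:distortion}, the integrands are bounded independently of $R$. Letting $R \to \infty$, we see that $A\ell-\ell$ is bounded and has integral zero. In particular, $Av-v$ is bounded below.

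Next apply it to $v_R=\max(v,-R)$, which is bounded by (F3). Where $v \geq -R$ we have $Av_R-v_R \geq Av-v$, and elsewhere we have $Av_R-v_R \geq 0$. So
$$\int_{\{v \geq -R\}} (Av-v)\,d\mu \leq 0.$$
Since $v$ is finite almost everywhere, letting $R \to \infty$ gives $\int (Av-v)\,d\mu \leq 0$. Now integrate equation \ref{eq:Av}.
\end{proof}

\begin{lemma}
\label{lem:correlation}
We have
$$\int \avg_{|z|=\rho} \tr\big(Q(\gamma_zS)Q(S)\big)\,d\mu(S) \geq (1-\rho^2)^k.$$
\end{lemma}
\begin{proof}
Fix $S$ with $H(S) \neq 0$. Locally in $z$, the function $\tr\big(H(S_z)H(S)\big)$ is the squared modulus of the holomorphic function $\sigma(S)^*\sigma(S_z)$. So its logarithm is subharmonic, and
$$\avg_{|z|=\rho} \log \tr\big(H(S_z)H(S)\big) \geq 2\log \tr H(S).$$
Since $Q(\gamma_zS)=Q(S_z)$, this can be rewritten as
$$\avg_{|z|=\rho} \log \tr\big(Q(\gamma_zS)Q(S)\big) \geq -G(S).$$
Integrate over $S$, and apply Lemma \ref{lem:growth} and Jensen's inequality.
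\end{proof}

\subsection{Proof of the Counting Theorem}
\begin{proof}[Proof of Theorem \ref{thm:counting}]
Normalize the form as in Lemma \ref{lem:balance}. We may assume that $J=J(\Lambda)$ is finite. Let $\Pi$ be the spectral projection of $\sL$ onto $[0,\Lambda)$. The entries $Q_{ij}$ are $\SO(2)$-invariant functions, and $\sum_{i,j} \|Q_{ij}\|_2^2=1$.

We claim that $\sum_{i,j} |\langle Q_{ij},f\rangle|^2 \leq 1/N$ for every unit vector $f \in L^2(\mu)$. By duality, it suffices to bound $|\langle \tr(BQ),f\rangle|^2$ for each matrix $B$ with $\tr(B^*B)=1$. Two applications of the Cauchy--Schwarz inequality give
$$|\langle \tr(BQ),f\rangle|^2 \leq \int |\tr(BQ)|^2\,d\mu \leq \int \tr(B^*BQ)\,d\mu=\frac1N.$$
This proves the claim. Summing over an orthonormal basis of the range of $\Pi$, we obtain $\sum_{i,j} \|\Pi Q_{ij}\|_2^2 \leq J/N$.

By \S \ref{sect:laplacian}, we have the operator inequality $A_\rho \leq \varphi_\Lambda(\rho) I+\big(1-\varphi_\Lambda(\rho)\big)\Pi$. The integral in Lemma \ref{lem:correlation} equals $\sum_{i,j} \langle A_\rho Q_{ij},Q_{ij}\rangle$. Therefore
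$$(1-\rho^2)^k \leq \varphi_\Lambda(\rho)+\big(1-\varphi_\Lambda(\rho)\big)\frac JN \quad \text{for all $\rho \in (0,1)$.}$$
Comparing the coefficients of $\rho^2$ as $\rho \to 0$ gives $-k \leq -\Lambda+\Lambda J/N$. This is the first statement. It implies that $J(\Lambda)>1$ whenever $\frac{kN}{N-1}<\Lambda \leq \frac14$, which gives the second.
\end{proof}

\section{Small eigenvalues}
\label{sect:eigenvalues}
We now prove the results of \S \ref{sect:results}.

\begin{proof}[Proof of Theorem \ref{thm:covers}]
Apply Theorem \ref{thm:counting} to the five columns of the table in Theorem \ref{thm:existence}. The values of $\frac{kN}{N-1}$ are
$$\frac{4}{27}, \quad \frac{6}{25}, \quad \frac{7}{48}, \quad \frac{4}{49} \quad \text{and} \quad \frac{2(n-1)}{(n-2)^2}.$$
The first four are less than $\frac14$. The last is decreasing in $n$, and equals $\frac{20}{81}<\frac14$ when $n=11$.
\end{proof}

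\begin{proof}[Proof of Theorem \ref{thm:gap}]
Take $d=4$ in Theorem \ref{thm:existence}. The partitions are $4$ and $2+2$, so we get a form on $\sH_n$ of weight $\frac{8}{n-2}$ and rank $2$. For $n \geq 67$ we have $\frac{16}{n-2}<\frac14$, so Theorem \ref{thm:counting} applies. Pulling back functions to $\sH_n[q]$ is an equivariant isometry which preserves means, so $\lambda_1(\sH_n[q]) \leq \lambda_1(\sH_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many}]
Take $d=\lfloor \Lambda(n-2)/4 \rfloor$ in Theorem \ref{thm:existence}. The resulting form has weight at most $\Lambda/2$, so $J(\Lambda) \geq N/2$. Let $j$ be the largest integer with $j(j+1) \leq d$. Every subset of $\{2,\ldots,j\}$ extends to a partition of $d$ by adding a single part larger than $j$. So $N \geq 2^{j-1}$, and $j$ is asymptotic to $\frac12\sqrt{\Lambda n}$. By \cite{AG13}, the number $J(\Lambda)-1$ counts the eigenvalues in $(0,\Lambda)$.
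\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mixing}]
By Theorem \ref{thm:gap} and \cite{AG13}, there is a real unit eigenfunction $f$ with eigenvalue $0<\lambda \leq \frac{16}{n-2}$. Write $\lambda=s(1-s)$ with $0<s<\frac12$, so that $s \leq 2\lambda$. The correlation in question equals $\varphi_\lambda(\tanh \tau)$. The integrand in equation \ref{eq:spherical} is then at least $e^{-2s\tau}$, which is at least $e^{-4\lambda\tau}$.
\end{proof}

\end{document}
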